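# Perfectoid splitting of smooth schemes with nef anticanonical bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be smooth and projective of relative dimension $n$ over an unramified regular local ring of residue characteristic $p$. We prove that $X$ is perfectoid split if $-K_X$ is nef and $p>n$, and globally $+$-regular if $-K_X$ is ample and $p\ge n$. Yoshikawa proved this for Calabi–Yau and Fano hypersurfaces of degree prime to $p$. We deduce his mixed-characteristic weak ordinarity conjecture for all families of projective Calabi–Yau varieties. We also treat ramified bases, and show that the bound for perfectoid splitting is optimal for every prime, dimension and ramification index.

## 1. Introduction

Following [IY1], a quasi-compact separated scheme $X$ is *perfectoid split* if there is an affine morphism $\pi\colon Y\to X$ such that the $p$-adic completion of $Y$ is a perfectoid formal scheme and $\mathcal O_X\to\pi_*\mathcal O_Y$ is a filtered colimit of split morphisms. A normal integral scheme $X$ is *globally $+$-regular* if $\mathcal O_X\to f_*\mathcal O_{X'}$ splits for every finite surjection $f\colon X'\to X$ with $X'$ integral [BM+].

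### Previous results

Yoshikawa [Y, Theorem A] proved that a smooth Calabi–Yau hypersurface of relative dimension $n$ over a complete unramified discrete valuation ring is perfectoid split if $p>n$ and $p$ does not divide its degree. He noted that the bound is sharp for $n=2$. He also proved that smooth Fano hypersurfaces of degree prime to $p$ over such rings are globally $+$-regular if $p\ge n$ [Y, Theorem B]. He conjectured that every family of Calabi–Yau varieties over a smooth $\mathbb Z$-scheme is perfectoid split at a dense set of closed points [Y, Conjecture 1.2].

Other known perfectoid split schemes include elliptic curves over $W(k)$ and canonical lifts of ordinary abelian varieties [IY1]. Global $+$-regularity of del Pezzo surfaces was studied by Yoshikawa and Onuki; see [On]. In characteristic $p>5$, smooth Fano threefolds are quasi-$F$-split [F3]. In the converse direction, Ishizuka and Yoshikawa show that perfectoid splitting over $W(k)$ forces the de Rham complex of the closed fibre to decompose [IY2].

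### New results

**Theorem A.** *Let $(R,\mathfrak m)$ be a regular local ring of residue characteristic $p$ with $p\notin\mathfrak m^2$. Let $X$ be a smooth projective $R$-scheme with geometrically connected fibres of dimension $n\ge1$.*

1. *If $-K_{X/R}$ is nef on the closed fibre and $p>n$, then $X$ is perfectoid split.*
2. *If $-K_{X/R}$ is ample and $p\ge n$, then $X$ is globally $+$-regular.*

Nothing is assumed about equations, ordinarity, or torsion in cohomology. Part (1) covers all projective Calabi–Yau, hyperkähler and abelian schemes with $p>n$. For hypersurfaces it removes the condition on the degree, so it applies, for example, to quintic threefolds over $\mathbb Z_5$. Part (2) covers all smooth Fano threefolds over $W(k)$ for $p\geq 3$.

**Corollary.** *Let $Z$ be smooth over $\mathbb Z$, and let $\mathcal X\to Z$ be a smooth projective family of $n$-dimensional Calabi–Yau varieties. Then $\mathcal X\times_Z\operatorname{Spec}\mathcal O_{Z,z}$ is perfectoid split for every $z\in Z$ of residue characteristic $p>n$.*

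Indeed, Theorem A applies to $R=\mathcal O_{Z,z}$. A proper family with projective fibres is projective over a dense open subset of $Z$. So [Y, Conjecture 1.2] holds for projective Calabi–Yau varieties, at all closed points of a dense open set.

For the ramified version, let $(R,\mathfrak m,k)$ be a complete regular local ring of mixed characteristic and dimension $d$, with $k$ perfect. Define $e$ by $p\in\mathfrak m^e\setminus\mathfrak m^{e+1}$. Choose a regular system of parameters and write
$$R=A/(E),\qquad A=W(k)[[u_1,\dots,u_d]],\qquad E=p-g,\quad g\in(u_1,\dots,u_d)^e. \tag{1.1}$$

**Theorem B.** *Let $X$ be a smooth projective $R$-scheme with geometrically connected fibres of dimension $n\ge1$. Assume that $X$ lifts to a smooth projective scheme over $A/(E^2)$.*

1. *If $-K_{X_k}$ is nef and $en<p$, then $X$ is perfectoid split.*
2. *If $-K_{X_k}$ is ample and $e(n-1)<p$, then $X$ is globally $+$-regular.*

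The lifting hypothesis holds if $X$ is defined over $W(k)$ or is a complete intersection in $\mathbb P^N_R$. When $e=1$ it holds for all $X$ (§6).

**Theorem C.** *Let $R$ be a complete discrete valuation ring of mixed characteristic, with perfect residue field $k$ and ramification index $e$. Let $\mathcal E$ be an elliptic curve over $W(k)$ with supersingular reduction. Then $\mathcal E_R^{\,n}$ is perfectoid split if and only if $en<p$.*

Thus the bounds in A(1) and B(1) are optimal for all $p,n,e$. We do not claim optimality in the Fano case. The Fano results of [Y] also include some singular hypersurfaces and some primes $p<n$, which we do not treat.

### Method

We replace the computations with equations in [Y] by the prismatic cohomology of a torus bundle over $X$. The kernel of the linearized Frobenius on $H^n$ is killed by $E^n$. When $en<p$, this makes the semilinear Frobenius injective with finite-length coefficients. Akizuki–Nakano vanishing then transfers the injectivity to an affine perfectoid cover.

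The bound on Frobenius comes from [BMS, BS], and its use in low ramification is familiar from [Mi, LL]. Lemma 3.1 uses the argument of Deligne–Illusie [DI]. In the Fano case, we use Frobenius to reach the range of Serre vanishing, as in [Ha].

## 2. Preliminaries

In §§2–5 we use the notation of Theorem B and put $\omega=\omega_{X/R}$. In both parts of that theorem, $n\le p$.

Give $A$ the Frobenius lift $\phi$ extending that of $W(k)$, with $\phi(u_i)=u_i^p$. It is finite free, and $(A,(E))$ is a bounded prism. The image of $E$ in $k[[u_1,\dots,u_d]]$ has order exactly $e$, since otherwise $p\in\mathfrak m^{e+1}$.

Tensor products of complexes are derived. For an ideal $\mathfrak a\subset A$, put $\mathfrak a_r=\phi^r(\mathfrak a)A$, and write $K/\mathfrak a$ for $K\otimes_AA/\mathfrak a$.

### 2.1. Two lemmas

Say that a quasi-coherent $\mathcal O_X$-algebra $\mathcal B$ has *property (S)* if $\mathcal O_X\to\mathcal F$ splits for every coherent subsheaf $\mathcal F\subset\mathcal B$ containing $1$. In that case $\mathcal O_X\to\mathcal B$ is a filtered colimit of split morphisms.

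The functor $H^n(X,-)$ is right exact on quasi-coherent sheaves, so it commutes with tensoring by $R$-modules.

**Lemma 2.1.** *Suppose that $H^n(X,\omega)\to H^n(X,\omega\otimes\mathcal B)$ is injective modulo every ideal of finite colength in $R$. Then $\mathcal B$ has property (S).*

*Proof.* The same injectivity holds for $H^n(X,\omega)\to H^n(X,\omega\otimes\mathcal F)$. So this map is injective after tensoring with $\varinjlim_j R/(u_1^j,\dots,u_d^j)$, the injective hull of $k$. By Matlis duality, its $R$-dual is surjective. Grothendieck duality gives
$$\operatorname{Hom}_R(H^n(X,\mathcal G),R)=\operatorname{Hom}_X(\mathcal G,\omega)$$
for coherent $\mathcal G$. Hence $\operatorname{Hom}(\mathcal F,\mathcal O_X)\to\operatorname{Hom}(\mathcal O_X,\mathcal O_X)$ is surjective. ∎

For a $\delta$-$A$-algebra $D$, put $D_\infty=\varinjlim_\phi D$. This is an $A$-algebra through the first term.

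**Lemma 2.2.** *The $p$-adic completion of $D_\infty/ED_\infty$ is perfectoid.*

*Proof.* The ring $F=D_\infty/p$ is perfect, and $D_\infty/p^m=W_m(F)$ by [BS, Lemma 2.28 and Corollary 2.31]. Let $\hat F$ be the completion of $F$ at the image $\bar E$ of $E$.

Since $[\bar E]^m\in EW_m(F)$, the ring $W_m(F)/E$ is a quotient of $W_m(F/\bar E^{j})$ for large $j$. Hence $W_m(F)/E=W_m(\hat F)/E$.

Now $E$ is distinguished, so $(W(\hat F),(E))$ is a perfect prism. By [BS, Theorem 3.10], $W(\hat F)/E$ is perfectoid, and in particular $p$-adically complete. It is therefore the required completion. ∎

### 2.2. Prismatic cohomology and weights

Let $A'$ be an $A$-flat $\delta$-$A$-algebra and $C$ an $A'/E$-algebra. Write $\Delta=\Delta(C/A')$ for the derived prismatic cohomology of the $p$-completion of $C$, relative to the $(p,E)$-completion of $A'$. Put $\bar\Delta=\Delta\otimes_AR$. We trivialize Breuil–Kisin twists using $E$. We use the following results [BS, Theorem 4.11, Construction 7.6, Lemma 7.7, Theorem 15.3]; see also [BL, §§4.1, 5.1].

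**(P1)** The complex $\Delta$ is functorial in $(A',C)$, commutes with completed base change in $A'$, and has a natural semilinear Frobenius $\phi$.

**(P2)** The complex $\bar\Delta$ is a commutative algebra in $D(C)$. It has a natural increasing filtration, exhaustive after $p$-completion, whose graded pieces are the $p$-completions of $\bigwedge^iL_{C/(A'/E)}[-i]$ for $i\ge 0$.

**(P3)** Suppose $C$ is smooth over $A'/E$. Then $H^*(\bar\Delta)$ is the algebra of $p$-completed differential forms. The linearized Frobenius $\phi^*\Delta\to\Delta$ maps the Nygaard filtration to the $E$-adic filtration. Both are complete, and the map on $j$-th graded pieces is $\tau^{\le j}\bar\Delta\to\bar\Delta$. Consequently the cone of $\phi^*\Delta\to\Delta$ has a natural finite filtration with graded pieces $\tau^{>j}\bar\Delta$, $j\ge0$.

**(P4)** If $\bar\Delta$ is concentrated in degree $0$, then $\Delta$ is an $E$-torsion-free $\delta$-$A'$-algebra with Frobenius lift $\phi$.

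We always tensor these complexes with an $A$-module $M$ of finite length, after which the completions can be ignored.

Suppose now that $A'$ and $C$ are compatibly graded by $\Lambda=\mathbb Z^s$, with $A$ in degree $0$ and $\delta(A'_w)\subset A'_{pw}$. Give $A'[\Lambda]$ the $\delta$-structure with $\delta(t^w)=0$. The coaction $x\mapsto xt^{\deg x}$ is a map of pairs $(A',C)\to(A'[\Lambda],C[\Lambda])$. Functoriality for this map, followed by base change along the inclusion $A'\subset A'[\Lambda]$, gives a coaction
$$\Delta\otimes_AM\longrightarrow(\Delta\otimes_AM)\otimes_AA[\Lambda].$$

So the cohomology groups of $\Delta\otimes_AM$ are $\Lambda$-graded. We call these degrees *weights*. The same construction applies to the filtrations above, to cones, and to finite Čech limits, and the resulting long exact sequences are graded. On differential forms it gives the usual grading. Since $\phi(t^w)=t^{pw}$, Frobenius multiplies weights by $p$. Likewise, if $x$ has weight $w$, then $x\otimes1$ has weight $pw$ in the Frobenius pullback, and the linearized Frobenius preserves weights.

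## 3. Injectivity of Frobenius

Let $L_1,\dots,L_s$ be line bundles on $X$ that extend to the given lift over $A/(E^2)$. For $w\in\Lambda$, put $L^w=\bigotimes_i L_i^{w_i}$. The torus bundle
$$T=\operatorname{Spec}_X\bigoplus_{w\in\Lambda}L^w$$
is smooth over $R$ and lifts to $A/(E^2)$.

Fix a finite affine cover of $X$. Let $X_\sigma$ run through its finite intersections, and let $\operatorname{Spec}C_\sigma\subset T$ be the preimage of $X_\sigma$. Put
$$K=R\lim_\sigma\Delta(C_\sigma/A).$$
This is the prismatic cohomology of the $p$-adic completion $\hat T$.

The sheaf $\Omega^1_{T/R}$ is an equivariant extension of $\mathcal O_T^{\oplus s}$ by the pullback of $\Omega^1_{X/R}$. Therefore $R\Gamma(T_k,\Omega^a_{T_k})_w$ is a finite iterated extension of copies of the complexes
$$R\Gamma(X_k,\Omega_{X_k}^{a'}\otimes L^w),\qquad a-s\le a'\le a. \tag{3.1}$$

Setting $u_i=0$ gives a map $A/(E^2)\to W_2(k)$, so $X_k$ lifts to $W_2(k)$. Since $n\le p$, [DI, Corollaire 2.8] gives $H^j(X_k,\Omega^{a}_{X_k}\otimes H^{-1})=0$ for $H$ ample and $j+a<n$. Hence
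$$H^j(T_k,\Omega^a_{T_k})_w=0\quad\text{if } j+a<n\text{ and }L^{-w}|_{X_k}\text{ is ample}. \tag{3.2}$$

**Lemma 3.1.** *For every $R$-module $M$ of finite length and every $w$, the structure map $H^n(X,L^w\otimes_RM)\to H^n(K\otimes_AM)_w$ is injective.*

*Proof.* Regard $\bar\Delta$ as a complex of sheaves on $\hat T$. A lift to $A/(E^2)$ splits $\tau^{\le1}\bar\Delta$ in $D(\mathcal O_{\hat T})$ [ALB, §3.2]. So there is a map $\Omega^1[-1]\to\bar\Delta$ inducing the identity on $\mathcal H^1$. For $i<p$, combine its $i$-th tensor power with the antisymmetrization $\Omega^i\to(\Omega^1)^{\otimes i}$ and the multiplication of $\bar\Delta$. This gives
$$\bigoplus_{i<p}\Omega^i[-i]\simeq\tau^{<p}\bar\Delta .$$
Thus $\mathcal O_{\hat T}\to\tau^{<p}\bar\Delta$ is split.

The cohomology sheaves of $\bar\Delta$ are $R$-flat, so $(\tau^{\ge p}\bar\Delta)\otimes_RM$ lies in degrees $\ge p\geq n$. Therefore
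$$H^n(\hat T,(\tau^{<p}\bar\Delta)\otimes_RM)\to H^n(\hat T,\bar\Delta\otimes_RM)$$
is injective. Compose the two injections and take weight $w$. ∎

**Proposition 3.2.** *Let $w\in\Lambda$. Assume one of the following:*

* *(i) $en<p$;*
* *(ii) $e(n-1)<p$ and $H^0(T_k,\Omega^n_{T_k})_{pw}=0$.*

*Then for every ideal $\mathfrak a\subset A$ of finite colength, the map*
$$\phi\colon H^n(K/\mathfrak a)_w\longrightarrow H^n(K/\mathfrak a_1)_{pw}$$
*is injective.*

*Proof.* Put $h=n$ in case (i) and $h=n-1$ in case (ii). Put $M=A/\mathfrak a_1$. Since $\phi\colon A\to A$ is flat, the map factors as
$$H^n(K/\mathfrak a)\xrightarrow{x\mapsto x\otimes1}H^n(K/\mathfrak a)\otimes_{A,\phi}A=H^n(\phi^*K\otimes_AM)\xrightarrow{\ \Phi\ }H^n(K\otimes_AM),$$
where $\Phi$ is induced by the linearized Frobenius.

We claim that $E^h$ kills $(\ker\Phi)_{pw}$. This module is a quotient of $H^{n-1}(\operatorname{Cone}(\phi^*K\to K)\otimes_AM)_{pw}$. By (P3), it has a finite filtration whose $j$-th graded piece is a subquotient of
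$$G_j=H^{n-1}\bigl(\hat T,(\tau^{>j}\bar\Delta)\otimes_AM\bigr)_{pw},\qquad j\ge0.$$
Each $G_j$ is an $R$-module, so it is killed by $E$.

The complex $R\otimes^L_AM$ is $[M\xrightarrow{E}M]$ in degrees $-1,0$. As the sheaves $\Omega^i$ are $R$-flat, $(\tau^{>j}\bar\Delta)\otimes_AM$ lies in degrees $\ge j$, and its cohomology sheaf in degree $j$ is $\Omega^{j+1}\otimes_RM[E]$. Hence $G_j=0$ for $j\ge n$, and
$$G_{n-1}=H^0(T,\Omega^n_{T/R}\otimes_RM[E])_{pw}.$$
In case (ii) this group vanishes too, since $M[E]$ is an iterated extension of copies of $k$. So only $G_0,\dots,G_{h-1}$ can be nonzero, which proves the claim.

Now let $x$ have weight $w$ and satisfy $\phi(x)=0$. By the claim, $x\otimes E^h=0$. Modulo $p$, the series $E^h$ has order $eh<p$. Therefore
$$E^h\notin(p,u_1^p,\dots,u_d^p)=\phi(\mathfrak m_A)A .$$
By Nakayama's lemma, $E^h$ is part of a basis of $A$ as a free module over itself via $\phi$. So $x\otimes E^h=0$ forces $x=0$. ∎

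## 4. Proof of Theorem B(1)

Choose very ample line bundles $L_1,L_2$ on the lift of $X$ such that $L_1\otimes L_2^{-1}$ is its relative canonical bundle. Apply §3 with $s=2$. Then $\omega=L^{w_0}$ for $w_0=(1,-1)$.

These bundles embed $X$ in $\mathbb P_R^{N_1}\times\mathbb P_R^{N_2}$. Let
$$S=A[x_0,\dots,x_{N_1},y_0,\dots,y_{N_2}],$$
with its usual $\mathbb Z^2$-grading and with $\delta(x_i)=\delta(y_j)=0$. Let $f_1,\dots,f_m\in S$ be homogeneous lifts of generators of the ideal of $X$.

Use the cover of $X$ by the opens $\{x_iy_j\ne0\}$. Each $X_\sigma$ is the nonvanishing locus of a monomial $z_\sigma$. With $S_\sigma=S[1/z_\sigma]$, we have
$$C_\sigma=S_\sigma/(E,f_1,\dots,f_m).$$
Put
$$P_\sigma=\Delta(C_\sigma/S_\sigma),\qquad K'=R\lim_\sigma P_\sigma .$$
There is a natural map $K\to K'$, compatible with Frobenius and with weights.

**Step 1.** *If $L^{-w}|_{X_k}$ is nef, then $H^n(K\otimes_AM)_w\to H^n(K'\otimes_AM)_w$ is injective for every $A$-module $M$ of finite length.*

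Let $Q$ be the cone of $K\to K'$. It suffices to show that $H^i(Q\otimes_AM)_w=0$ for $i<n$. By induction on length, we may take $M=k$.

Let $V$ be the free $R$-module on the $dx_i$ and $dy_j$. There is a transitivity triangle
$$\Omega^1_{C_\sigma/R}\to L_{C_\sigma/(S_\sigma/E)}\to V\otimes_RC_\sigma[1].$$
Recall that $\bigwedge^b(V[1])=\Gamma^b(V)[b]$, where $\Gamma^b$ is the divided power. So $\bigwedge^iL_{C_\sigma/(S_\sigma/E)}[-i]$ has a natural finite filtration with graded pieces
$$\Omega^a_{C_\sigma/R}\otimes_R\Gamma^b(V)[-a],\qquad a+b=i.$$
Its first step, with $b=0$, is the natural map from $\Omega^i_{C_\sigma/R}[-i]$. By (P2), $Q\otimes_Ak$ is therefore a filtered colimit of finite iterated extensions of the complexes
$$R\Gamma(T_k,\Omega^a_{T_k})\otimes_k\Gamma^b(V_k)[-a],\qquad a\ge0,\ b\ge1.$$

For $b\geq 1$, every weight $v$ of $\Gamma^b(V_k)$ lies in $\mathbb N^2\setminus\{0\}$. So $L^{v-w}$ is ample on $X_k$. By (3.2), the weight $w$ part of each of these complexes lies in degrees $\ge n$. This proves Step 1.

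**Step 2.** *Each $P_\sigma$ is an $E$-torsion-free $\delta$-$S_\sigma$-algebra in which $E$ divides every $f_i$. For $\mathfrak a$ of finite colength, $K'/\mathfrak a$ is the Čech complex of the rings $P_\sigma/\mathfrak aP_\sigma$.*

The surjection $S_\sigma/E\to C_\sigma$ is a map of smooth $R$-algebras, so its conormal module $I/I^2$ is projective. The graded pieces in (P2) are thus the completions of the $R$-flat modules $\Gamma^i(I/I^2)$, placed in degree $0$.

It follows that $P_\sigma\otimes^L_AR$ and $P_\sigma\otimes^L_Ak$ are concentrated in degree $0$. So (P4) applies, and by induction on length $P_\sigma\otimes^L_AM$ is concentrated in degree $0$ for every $M$ of finite length. Finally, $S_\sigma\to P_\sigma/E$ factors through $C_\sigma$, so $f_i\in EP_\sigma$.

**Step 3.** *Construction of the cover.*

Let
$$D=S\{v_1,\dots,v_m\}/(Ev_1-f_1,\dots,Ev_m-f_m)_\delta$$
be the $\delta$-$S$-algebra with these generators and relations. It is graded by $\deg\delta^j(v_i)=p^j\deg f_i$, and $\delta$ multiplies degrees by $p$. Since $\phi(z_\sigma)=z_\sigma^p$, the localization $D_\sigma=D[1/z_\sigma]$ is again a graded $\delta$-ring. By Step 2, the assignment $v_i\mapsto f_i/E$ defines $\delta$-$S_\sigma$-algebra maps
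$$D_\sigma\longrightarrow P_\sigma, \tag{4.1}$$
compatible as $\sigma$ varies.

Grade $B=D_\infty/ED_\infty$ by $\Lambda[1/p]$, giving degree $w/p^r$ to an element of degree $w$ in the $r$-th term of the colimit. Each $B[1/z_\sigma]$ is a graded $C_\sigma$-algebra. So there is a quasi-coherent $\mathcal O_X$-algebra $\mathcal B$ with
$$\mathcal B(X_\sigma)=B[1/z_\sigma]_0=\bigl((D_\sigma)_0\bigr)_\infty/(E).$$
The degree $0$ part $(D_\sigma)_0$ is a $\delta$-$A$-algebra. By Lemma 2.2, the $p$-adic completion of $Y=\operatorname{Spec}_X\mathcal B$ is perfectoid.

**Step 4.** *The algebra $\mathcal B$ has property (S).*

Let $\mathfrak a\subset A$ have finite colength and contain $E$. Since $(\omega\otimes\mathcal B)(X_\sigma)=B[1/z_\sigma]_{w_0}$, we have
$$H^n(X,\omega\otimes\mathcal B/\mathfrak a\mathcal B)=\varinjlim_{r}\check H^n(D_\bullet/\mathfrak a_rD_\bullet)_{p^rw_0}, \tag{4.2}$$
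with transition maps $\phi$.

Let $0\ne\eta\in H^n(X,\omega/\mathfrak a\omega)$. By Lemma 3.1, its image in $H^n(K/\mathfrak a)_{w_0}$ is nonzero. Applying Proposition 3.2(i) repeatedly gives
$$\phi^r(\eta)\ne0\quad\text{in }H^n(K/\mathfrak a_r)_{p^rw_0}\quad\text{for all }r.$$
The bundle $L^{-p^rw_0}=\omega^{-p^r}$ is nef on $X_k$. By Steps 1 and 2, $\phi^r(\eta)$ stays nonzero in $\check H^n(P_\bullet/\mathfrak a_rP_\bullet)$.

This last class is also the image under (4.1) of the class defined by $\eta$ in the $r$-th term of (4.2). Indeed, for $r=0$ both classes are induced by the unique $S_\sigma$-algebra maps $C_\sigma\to P_\sigma/E$, and (4.1) commutes with $\phi$.

So $\eta$ is nonzero in every term of (4.2), hence in the colimit. By Lemma 2.1, $\mathcal B$ has property (S). Thus $X$ is perfectoid split. ∎

**Remark 4.1 (weighted hypersurfaces).** The proof also covers the quasi-smooth weighted Calabi–Yau hypersurfaces of [Y, Theorem 3.2], with no condition on the degree. Let $X=\operatorname{Proj}R[x_0,\dots,x_{n+1}]/(f)$, where $\deg f=\sum\deg x_i$, and suppose that the punctured affine cone $T$ is smooth over $R$. Take $\Lambda=\mathbb Z$, $S=A[x_0,\dots,x_{n+1}]$ and $w_0=0$.

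The dualizing sheaf of $X$ is $\mathcal O_X$, so Lemma 2.1 applies. Lifting $f$ lifts $T$. It remains to check (3.2) for $w<0$. The Koszul complex of $df$ resolves $\Omega^a_{T_k}$ in length $a$ by free $\mathcal O_{T_k}$-modules with generators of nonnegative weight. Since $H^j(T_k,\mathcal O)_w=0$ for $j<n$ and $w<0$, (3.2) follows. Hence $X$ is perfectoid split if $en<p$.

## 5. Proof of Theorem B(2)

Let $X^+$ be the normalization of $X$ in an algebraic closure of its function field, and let $\mathcal O^+$ be the corresponding $\mathcal O_X$-algebra. It suffices to show that $\mathcal O^+$ has property (S). Put $N_w=R\Gamma(X,\omega^w\otimes\mathcal O^+)$.

The scheme $X$ is regular of dimension $n+d$, and $\omega^{-1}$ is ample. We use two known results.

**(V1)** For $w>0$ and $i<n+d$, one has $H^i_{\mathfrak m}(N_w)=0$. This is Bhatt's vanishing theorem [Bh], in the form of [BM+, §3].

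**(V2)** For $w\gg0$, the map $H^{n+d}_{\mathfrak m}(R\Gamma(X,\omega^w))\to H^{n+d}_{\mathfrak m}(N_w)$ is injective. This is the Matlis dual of the equality $\mathbf B^0(X,\omega_X\otimes H^w)=H^0(X,\omega_X\otimes H^w)$, valid for $X$ regular, $H$ ample and $w\gg0$ [BM+, §5].

For $N\in D(R)$, Koszul duality gives $N\otimes_Rk\simeq R\operatorname{Hom}_R(k,R\Gamma_{\mathfrak m}N)[d]$. Also, for $w\gg0$ the complex $R\Gamma(X,\omega^w)$ is a free module placed in degree $n$. So (V1), and (V2) restricted to socles, give
$$N_w\otimes_Rk\in D^{\ge n}\quad(w>0),\qquad H^n(X_k,\omega^w)\hookrightarrow H^n(N_w\otimes_Rk)\quad(w\gg0). \tag{5.1}$$

Apply §3 with $s=1$ and $L_1=\omega$.

**Step 1.** *Proposition 3.2(ii) applies for every $w>0$.*

By (3.1), it suffices that $H^0(X_k,\omega^{1+pw})$ and $H^0(X_k,\Omega^{n-1}_{X_k}\otimes\omega^{pw})$ vanish. The first vanishes because $\omega^{-1}$ is ample. The second vanishes by the theorem of [DI] quoted in §3.

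**Step 2.** *Prismatic cohomology over $X^+$.*

Choose compatible $p$-power roots of the $u_i$ in $\mathcal O(X^+)$. They make $\mathcal O^+$ an algebra over $A_\infty/E$, where $A_\infty=A[u_1^{1/p^\infty},\dots,u_d^{1/p^\infty}]$. Put
$$C_\sigma^+=C_\sigma\otimes_{\mathcal O(X_\sigma)}\mathcal O^+(X_\sigma),\qquad K^+=R\lim_\sigma\Delta(C_\sigma^+/A_\infty).$$
There is a natural map $K\to K^+$, compatible with Frobenius and with weights.

The rings $A_\infty/E$ and $\mathcal O^+(X_\sigma)$ are $p$-torsion-free. Their $p$-completions are perfectoid, by Lemma 2.2 and [BIM, Example 3.8]. So the cotangent complex between them vanishes after $p$-completion [BMS, Lemma 3.14]. The completed cotangent complex of $C_\sigma^+$ over $A_\infty/E$ is therefore free on the invariant relative form $d\log t$ of the $\mathbb G_m$-torsor $T$. This form has weight $0$.

By (P2), for every $R$-module $M$ of finite length there is a triangle
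$$N_w\otimes_RM\to(K^+\otimes_AM)_w\to N_w\otimes_RM[-1]. \tag{5.2}$$
Let $w>0$. By (5.1), $(K^+\otimes_Ak)_w$ lies in degrees $\ge n$, and its $H^n$ is $H^n(N_w\otimes_Rk)$. By induction on length,
$$H^{n-1}(K^+\otimes_AM)_w=0 \tag{5.3}$$
for every $A$-module $M$ of finite length.

**Step 3.** *There is $w_1$ such that $H^n(K\otimes_AM)_w\to H^n(K^+\otimes_AM)_w$ is injective for all $w\ge w_1$ and all $A$-modules $M$ of finite length.*

For $w\gg0$, Serre vanishing, Serre duality and (3.1) give $H^j(T_k,\Omega^a_{T_k})_w=0$ for all $j<n$ and all $a$. By (P2), $H^n(K\otimes_Ak)_w=H^n(X_k,\omega^w)$. So the case $M=k$ follows from (5.1) and Step 2. This fixes $w_1$.

Now let $0\to M'\to M\to M''\to0$ be exact, with the assertion known for $M'$ and $M''$. Suppose $x\in H^n(K\otimes M)_w$ dies in $H^n(K^+\otimes M)$. Then $x$ dies in $H^n(K\otimes M'')$, so it comes from some $x'\in H^n(K\otimes M')_w$. By (5.3) for $M''$, the class $x'$ dies in $H^n(K^+\otimes M')$. Hence $x'=0$, and so $x=0$.

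**Step 4.** *Conclusion.*

Let $\mathfrak a\subset A$ have finite colength and contain $E$, and let $0\ne\eta\in H^n(X,\omega/\mathfrak a\omega)$. Choose $r$ with $p^r\ge w_1$.

By Lemma 3.1 and Step 1, $\phi^r(\eta)\ne0$ in $H^n(K/\mathfrak a_r)_{p^r}$. By Step 3, it stays nonzero in $H^n(K^+/\mathfrak a_r)$. Since $K\to K^+$ commutes with $\phi$, the image of $\eta$ in $H^n(K^+/\mathfrak a)$ is nonzero.

By (5.2), the map to this group factors through
$$H^n(N_1\otimes_RA/\mathfrak a)=H^n(X,\omega\otimes\mathcal O^+/\mathfrak a\mathcal O^+).$$
So $\eta$ is nonzero there. By Lemma 2.1, $\mathcal O^+$ has property (S). ∎

## 6. Proof of Theorem A

Choose a flat local map $R\to R'$ such that $R'$ is complete Noetherian, has maximal ideal $\mathfrak mR'$, and has algebraically closed residue field $k$ (EGA $0_{\mathrm{III}}$, 10.3.1). Then $R'$ is regular and unramified, so $R'=W(k)[[u_2,\dots,u_d]]$.

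In (1.1), take $E=p-u_1$. The map $A\to R'$ then has a ring section, and base change along it lifts $X_{R'}$ to $A$. So Theorem B applies to $X_{R'}$ with $e=1$. Let $q\colon X_{R'}\to X$ be the projection, which is affine.

Let $\mathcal F$ be coherent on $X$. A map $\mathcal O_X\to\mathcal F$ splits if and only if $\operatorname{Hom}(\mathcal F,\mathcal O_X)\to\operatorname{Hom}(\mathcal O_X,\mathcal O_X)$ is surjective. By faithfully flat base change, this can be checked after applying $q^*$.

For (1), let $\mathcal B$ be the algebra on $X_{R'}$ constructed in §4. Let $\mathcal F\subset q_*\mathcal B$ be coherent and contain $1$. The image of $q^*\mathcal F\to\mathcal B$ is coherent and contains $1$, so $\mathcal O\to q^*\mathcal F$ splits. Thus $q_*\mathcal B$ has property (S), and $Y\to X_{R'}\to X$ is the required cover.

For (2), let $f\colon X'\to X$ be a finite surjection. Some irreducible component of $X'_{R'}$ dominates the integral scheme $X_{R'}$. This gives an algebra map $q^*f_*\mathcal O_{X'}\to\mathcal O^+$. By §5, $\mathcal O\to q^*f_*\mathcal O_{X'}$ splits. Hence so does $\mathcal O_X\to f_*\mathcal O_{X'}$. ∎

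## 7. Proof of Theorem C

Put $X=\mathcal E_R^{\,n}$. If $en<p$, Theorem B(1) applies, since $X$ is defined over $W(k)$.

Suppose $en\ge p$. Let $\varpi$ be a uniformizer of $R$, and let $Y\to X$ be any affine morphism such that the $p$-adic completion of $Y$ is perfectoid.

Pull back a generator of $H^1(\mathcal E_k,\mathcal O)$ along the $n$ projections to obtain classes $\alpha_1,\dots,\alpha_n\in H^1(X,\mathcal O_X/p)$. By supersingularity, the absolute Frobenius kills each $\alpha_i$. By the Künneth formula, the product $\alpha_1\cdots\alpha_n$ is nonzero in $H^n(X,\mathcal O_X/\varpi)$.

Frobenius is surjective on the sheaf $\mathcal O_Y/p$. Let $\mathcal I$ be its kernel. The pullback of each $\alpha_i$ comes from $H^1(Y,\mathcal I)$. So the pullback of their product comes from $H^n(Y,\mathcal I^n)$.

We claim that $\mathcal I^n\subset\varpi\cdot(\mathcal O_Y/p)$. This is local, so consider a perfectoid $R$-algebra $B$. By [BMS, Lemmas 3.9 and 3.10], there is $\rho\in B$ with $\rho^p\in pB^\times$, and Frobenius induces an isomorphism $B/\rho\to B/p$. Thus $\rho$ generates $\mathcal I$, and we must show that $\rho^n\in\varpi B$.

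The ring $B$ is reduced, and $B'=B/B[p^\infty]$ is perfectoid [CS, §2.1]. Injectivity of Frobenius $B'/\rho\to B'/\rho^p$ implies that an element of $B'[1/p]$ lies in $B'$ whenever its $p$-th power does. Now $(\rho^n/\varpi)^p$ is a unit multiple of $\varpi^{en-p}$, so $\rho^n/\varpi\in B'$. Lift this element to $b\in B$. Then $\rho^n-\varpi b$ is $p$-power torsion, and some power of it lies in $pB$. It is therefore nilpotent, hence zero. This proves the claim.

So $\alpha_1\cdots\alpha_n$ dies in $H^n(Y,\mathcal O_Y/\varpi)$. But a filtered colimit of split morphisms stays injective after reducing modulo $\varpi$ and applying $H^n(X,-)$. Hence $X$ is not perfectoid split. ∎
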